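\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title[Melnikov theory and positive metric entropy]{Melnikov Theory and Positive Metric Entropy in Hamiltonian Systems with Generic Time-periodic Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a pendulum under a time-periodic Hamiltonian perturbation of size $\eps$. Melnikov's method produces horseshoes, which have zero area. We obtain chaotic motions on sets of positive area.

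For a generic smooth perturbation and every small $\eps\neq0$, the time-one map has positive metric entropy. For a non-empty open set of Melnikov potentials, the orbits with positive Lyapunov exponent fill a fraction of the stochastic layer that stays bounded away from zero as $\eps\to0$.

Both results rest on the construction of a $C^4$-open set of area preserving maps of the disc with positive metric entropy. This construction also shows that positive metric entropy holds on an open and dense subset of the area preserving surface maps that have an elliptic periodic point, in the $C^r$ topology, $4\le r\le\infty$, and in the analytic topology.
\end{abstract}

\maketitle

\section{Introduction}

This paper shows that a typical perturbation of an integrable Hamiltonian system with one and a half degrees of freedom is chaotic on a set of \emph{positive measure}.

Melnikov theory \cite{Mel63}, developed in a global form by Gidea and de la Llave \cite{GL17}, is the usual way to detect chaos near an integrable system. An integral along the separatrix gives transverse homoclinic orbits, and these give horseshoes. A horseshoe has zero area, so it does not account for the chaos that is observed when an initial condition is picked at random. What is needed for that is a set of positive area with positive Lyapunov exponent.

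The known obstacle is that a conservative map near an integrable one has no invariant cone field on its chaotic region. There are tangencies and elliptic islands at all scales, and at a tangency an orbit may lose all the expansion that it has accumulated. We do not try to locate the tangencies or to exclude parameters. We construct an open set of maps for which large losses of expansion are rare, and then we find these maps inside generic systems.

\subsection{Model considered in this paper}

\subsubsection{Unperturbed system}
Let $\T=\R/\mathbb Z$. The pendulum is the Hamiltonian
\[
P(p,q)=\tfrac12p^2+V(q),\qquad (p,q)\in\R\times\T .
\]

\subsubsection{Hamiltonian perturbation}
The perturbed system is
\begin{equation}\label{ham}
H_\eps(p,q,t)=P(p,q)+\eps h(p,q,t;\eps),\qquad t\in\T,\quad|\eps|\le1,
\end{equation}
and $f_\eps$ is its time-one map. This is the model of \cite{GL17} with one pendulum, no rotator, and periodic Hamiltonian forcing.

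For an area preserving map $f$ put $\chi(z)=\limsup_n\frac1n\log\|Df^n(z)\|$. We say that $f$ has \emph{positive metric entropy} if $\chi>0$ on a bounded invariant set of positive area. On a compact surface this is the usual notion, by Pesin's formula \cite{Pes77}.

\subsubsection{Overview of the method}
We start from a smooth map $B$ of the disc that is a baker's transformation off a set of small area. Its stable lines are vertical. Its unstable lines are slightly tilted, in such a way that their slope is nowhere of class $C^3$ across the lines. For every map close to $B$ we prove three facts.

First, a long stretch of fast expansion is very rarely undone by the stretch that follows it. This would require a smooth map to carry the rough unstable directions onto the almost constant stable ones.

Second, the points whose forward expansion eventually falls below a fixed rate are covered by vertical strips, and those with the same property in the past by horizontal strips. So the two events are independent, up to a constant factor.

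Third, apart from the rare cancellations and the visits to the small exceptional set, expansion can be lost only along orbit segments on which both events occur at many times.

Together they give an inequality $x_{n+1}\le C\beta+Cx_n^2$, where $x_n$ is the area affected by losses of duration at most $n$ and $\beta$ is small. Hence $x_n$ is small for all $n$.

\subsubsection{Relation with Arnold diffusion}
The motivation of \cite{GL17} is the existence of drifting orbits, for which a proof in generic analytic systems has recently been presented \cite{Gul26}. We address the complementary question of the measure of the chaotic orbits. Our proof needs an invariant circle to confine the motion. With more degrees of freedom there is no such barrier, and we prove nothing in that case.

\subsubsection{Organization of the paper}
Section~\ref{sec:results} contains the hypotheses, the results and a discussion of earlier work. Section~\ref{sec:proofs} contains the proofs. The classical results that we quote are stated in Appendix~\ref{app}.

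\section{Set-up and main results}\label{sec:results}

\subsection{Assumptions for subsequent results}

\subsubsection{Assumptions \textbf{H1} and \textbf{H2}}\mbox{}

\textbf{H1.} \emph{The functions $V$ and $h$ are $C^\infty$.}

\textbf{H2.} \emph{The potential $V$ attains its maximum only at $q=0$, with $V(0)=0$ and $V''(0)=-\lambda^2$, $\lambda>0$.}

The space of perturbations $h$ carries the topology of uniform convergence of all derivatives on compact sets.

\subsubsection{Melnikov potential and separatrix maps}
Let $(p^0(\sigma),q^0(\sigma))$ be a homoclinic orbit of $P$ to $(0,0)$. The \emph{Melnikov potential} is
\[
\M(t)=\int_{-\infty}^{\infty}\big[h(p^0(\sigma),q^0(\sigma),t+\sigma;0)-h(0,0,t+\sigma;0)\big]\,d\sigma .
\]
For $c\in\T$ it defines the \emph{separatrix maps}
\begin{equation}\label{sep}
\mathcal S^\pm_c(t,E)=\big(t+c-\lambda^{-1}\log E',\;E'\big),\qquad E'=E\pm\M'(t),
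\end{equation}
on the part of $\T\times\R$ where $E,E'>0$. They preserve area.

\subsubsection{Assumption \textbf{H3}}
Theorem~\ref{thm:open} below provides a closed disc $\D$ and an open set $\U$ of maps $\D\to\R^2$. We say that an area preserving map $f$ has a \emph{baker island} if
\[
\Psi^{-1}\circ f^m\circ\Psi|_{\D}\in\U
\]
for some $m\ge1$ and some smooth embedding $\Psi$ of a neighborhood of $\D$ with constant Jacobian. This property is $C^4$-open, and it implies positive metric entropy.

\textbf{H3.} \emph{Each of the maps $\mathcal S^\pm_c$, $c\in\T$, has a baker island.}

This is a condition on $\lambda$ and $\M$ alone.

\subsection{Main results}

\begin{thm}\label{thm:open}
There exist a closed disc $\D\subset\R^2$, an area preserving $C^\infty$ diffeomorphism $B$ supported in $\inte\D$, and a $C^4$-open neighborhood $\U$ of $B$ in the space of area preserving embeddings $\D\to\R^2$, with the following property. Every $F\in\U$ has an invariant set of area at least $1/2$ on which $\chi\ge1$.
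\end{thm}

The next two statements give a Melnikov criterion for chaos of positive measure.

\begin{prop}\label{prop:H3}
For each $\lambda>0$, the potentials $\M$ that satisfy \textbf{H3} form a non-empty open subset of $C^5(\T)$. For each $V$ as in \textbf{H1} and \textbf{H2}, there are trigonometric polynomials $h(q,t)$ for which \textbf{H3} holds.
\end{prop}

\begin{thm}\label{thm:layer}
Assume \textbf{H1}, \textbf{H2} and \textbf{H3}. There are $c_0,C_0>0$ such that, for every small $\eps\ne0$, the map $f_\eps$ has a baker island and an invariant set $K_\eps\subset\{|P|\le C_0|\eps|\}$ with
\[
\operatorname{area}(K_\eps)\ge c_0|\eps|\log\frac1{|\eps|},\qquad
\chi\ge \frac{c_0}{\log(1/|\eps|)}\quad\text{on }K_\eps .
\]
\end{thm}

The layer $\{|P|\le C_0|\eps|\}$ has area of order $|\eps|\log(1/|\eps|)$. Thus $K_\eps$ fills a definite fraction of it.

Without \textbf{H3} we have the following genericity results.

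\begin{thm}\label{thm:families}
Let $V$ be $C^\infty$, and let $\mathcal A$ be an open annulus filled by periodic orbits of $P$ whose period is not constant. There is a residual set of perturbations $h$ such that, for some $\eps_0(h)>0$ and \emph{every} $\eps$ with $0<|\eps|\le\eps_0(h)$, the map $f_\eps$ has an invariant subset of $\mathcal A$ of positive area on which $\chi>0$.
\end{thm}

\begin{thm}\label{thm:generic}
Let $4\le r\le\infty$. Consider the $C^r$ diffeomorphisms of a closed surface that preserve a given area form and have an elliptic periodic point. Those with positive metric entropy contain a $C^r$-open and $C^r$-dense subset.

The same holds for real-analytic area preserving maps with an elliptic periodic point, in the analytic topology of \textup{(A5)}.
\end{thm}

\begin{rem}
We do not know whether \textbf{H3} is dense, and the results decide nothing for a given equation such as $\ddot q=\sin q+\eps\sin t$. In Theorem~\ref{thm:families} the dependence of $h$ on $\eps$ is used. Theorem~\ref{thm:generic} does not cover maps whose periodic points are all robustly hyperbolic.
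\end{rem}

\subsection{Comparison with related works}

The separatrix map is due to Zaslavsky and Filonenko \cite{ZF68}. Chirikov \cite{Chi79} used it to estimate the entropy of the stochastic layer, heuristically and numerically. Hyperbolic methods give chaotic sets of full Hausdorff dimension \cite{Gor12}, but they do not give positive area.

Smooth surface maps with positive metric entropy that are not Anosov were constructed by Katok \cite{Kat79} and Przytycki \cite{Prz82}. Berger and Turaev \cite{BT19} proved that such maps are $C^\infty$-\emph{dense} among the maps with an elliptic periodic point, which settled a conjecture of Herman \cite{Her98}. Their chaotic islands are bounded by coinciding separatrices, a structure that typical perturbations destroy. Density is much weaker than genericity here: in the $C^1$ topology the density holds, and yet a generic non-Anosov map has zero exponents almost everywhere \cite{Boc02}. So Theorem~\ref{thm:generic} is false for $r=1$.

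The closest results are very recent. A preprint of OpenAI \cite{OAI26} proves that the standard map of the torus has positive metric entropy for all large parameters, and Slijep\v{c}evi\'c \cite{Sli26} makes this quantitative. The outline of our proof of Theorem~\ref{thm:open}, a covering estimate for cancellations followed by an inequality across time scales, is the one described in \cite{Sli26}. Only the abstracts of these preprints were available to us. We use none of their results, and we claim no priority for this outline or for the use of approximate independence in it. Their theorems, as stated, concern one family of maps far from integrability. The new points here are stability under arbitrary perturbations and the resulting theorems for generic and nearly integrable systems. We know of no earlier open set of non-Anosov area preserving surface diffeomorphisms with positive metric entropy.

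The limited smoothness of invariant line fields, which drives Lemma~\ref{lem:cancel}, goes back to Anosov; see \cite{HK90}. The realization of arbitrary maps as rescaled iterates, through compositions of H\'enon-like maps and through discs of periodic points, is due to Turaev and his coauthors \cite{Tur03,GST07,GT10}. The use of a KAM circle to treat all the parameters of a family at once is due to Asaoka \cite{Asa17}.

\section{Proofs of the results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:open}}

We choose constants in the order
\[
N,\quad\theta,\quad n_0,\quad\beta,\quad M,\quad\kappa .
\]
The integers $N,n_0,M$ are large and the numbers $\theta,\beta,\kappa$ are small, each depending on the preceding ones. In particular $(N+12)\theta\le10^{-3}$. We put $\delta=\theta^2$ and $\eta=\delta/25$. The constants $C$, and those in $O(\cdot)$, do not depend on $\beta$, $M$, $\kappa$, the map or the orbit. Lebesgue measure is denoted by $|\cdot|$, and $e_1,e_2$ is the standard basis.

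\subsubsection{The map $B$}
Let $Q_i=[i\beta,1-i\beta]^2$, and let $\varrho(x,y)=(1-y,x)$ be the quarter turn of these squares.

For each $i$ there is an area preserving diffeomorphism $R_i$, supported in $\inte Q_{i-1}$, that equals $\varrho$ near $Q_i$. Indeed, for large $k$ an annulus of level curves of $(x-\frac12)^{2k}+(y-\frac12)^{2k}$ separates the boundaries of the two squares. In its action-angle coordinates $\varrho$ is $(\phi,I)\mapsto(\phi+\frac14,I)$. We replace $\frac14$ by a function of $I$ that goes from $\frac14$ to $0$.

For $a=0,\dots,M-1$ put
\[
c_a=M^{-2}(a/M)^3,\qquad \iota_a(x,y)=\big(x,(y+a)/M\big).
\]
Let $\Phi^s$ be a Hamiltonian flow supported in $\inte Q_0$ with $\Phi^s(x,y)=(x,y+sx)$ on $Q_1$ for $0\le s\le\beta/4$. Let $B$ be the map $R_0$, followed by the map that equals $\iota_a\Phi^{Mc_a}R_1^{-1}\iota_a^{-1}$ on each strip $\iota_a(Q_0)$ and is the identity elsewhere. Take a disc $\D\supset Q_{-3}$, and define
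\[
G_i=\bigcup_a\{(x,y):(Mx-a,y)\in Q_i\},\qquad i=1,2,3 .
\]
On the $a$-th component of $G_1$,
\begin{equation}\label{affine}
B(x,y)=\Big(Mx-a,\ \frac{y+a}M+c_a(Mx-a)\Big),\qquad
DB=A_a=\begin{pmatrix}M&0\\Mc_a&M^{-1}\end{pmatrix}.
\end{equation}

Let $F$ be area preserving and sufficiently $C^4$-close to $B$. In an annulus around $Q_0$ the map $B$ is an integrable twist map. By (A1), $F$ has an invariant closed topological disc $\Delta$ with $Q_0\subset\Delta\subset Q_{-1}$. Hence $|\Delta\setminus G_3|\le C\beta$. The following properties hold, with $Y=[\frac32\beta,1-\frac32\beta]$.

\begin{itemize}
\item[(P1)] The derivatives of orders $1$ to $4$ of $F^{\pm1}$ are bounded by $M^5$ on $Q_{-2}$.
\item[(P2)] On $G_1$ we have $DF=\operatorname{diag}(M,0)+O(M^{-1})$, and the derivatives of orders $2$ to $4$ are bounded by $\kappa$.
\item[(P3)] If $(x,y)\in G_2$, then $[y-\beta/3,y+\beta/3]\subset Y$, and $(x',y')\in\inte G_1$ whenever $|x'-x|\le M^{-3/2}$ and $y'\in Y$. The closed $M^{-3/2}$-neighborhood of $G_3$ lies in $G_2$.
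\item[(P4)] If $z,F(z)\in G_1$ and $|DF(z)v|\ge|v|$, then $|DF^2(z)v|\ge\frac M2|DF(z)v|$.
\end{itemize}
Property (P4) holds because the second component of $DF(z)v$ is $O(|v|/M)$. All four properties also hold for $F^{-1}$, with $x$ and $y$ exchanged and $G_i$ replaced by $F(G_i)$. We also require that $F$ be $\kappa$-close in $C^1$ to \eqref{affine} on $G_1$, and likewise for the inverses.

\subsubsection{A moving frame}
Write $z_j=F^j(z)$. The \emph{step $j$} is the passage between $z_j$ and $z_{j+1}$. It is \emph{good} if $z_j\in G_2$, and \emph{bad} otherwise. Put
\[
d(i,j)=\log_M\|DF^{j-i}(z_i)\| .
\]
This function is symmetric, satisfies the triangle inequality, and is at most $5|i-j|$.

For $w_0\ne0$ let $w_j=DF^j(z)w_0$ and $w_j^*=w_j^\perp/|w_j|^2$, where $(x,y)^\perp=(-y,x)$. Since $F$ preserves area,
\begin{equation}\label{frame}
DF(z_j)w_j^*=w_{j+1}^*+b_jw_{j+1},\qquad |b_j|\le\frac{M^5}{|w_j||w_{j+1}|}.
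\end{equation}
Here $b_j=b(z_j,w_j)$, and the function
\[
b(z,v)=\frac{\langle DF(z)v^\perp,DF(z)v\rangle}{|v|^2\,|DF(z)v|^2}
\]
is homogeneous of degree $-2$ in $v$. For $i\le j$ put $\Theta_{i,j}=b_i+\dots+b_{j-1}$. Iterating \eqref{frame} gives
\begin{equation}\label{norm}
|w_i||w_j||\Theta_{i,j}|\le\|DF^{j-i}(z_i)\|\le\frac{|w_j|}{|w_i|}+\frac{|w_i|}{|w_j|}+|w_i||w_j||\Theta_{i,j}| .
\end{equation}

\subsubsection{Cancellations are rare}
Let $Z_n$ be the set of $z\in\Delta$ that have at most $\delta n$ bad steps between the times $-n$ and $n$ and satisfy
\[
d(0,n)\ge(1-\delta)n,\qquad d(-n,n)\le\delta n .
\]

\begin{lem}\label{lem:cancel}
If $n\ge n_0/3$, then $|Z_n|\le M^{-n/20}$.
\end{lem}

\begin{proof}
Write $\ell_j=\log_M|w_j|$. For $z\in Z_n$, one of the vectors $w_0=e_1,e_2$ has $|w_n|\ge\frac12M^{(1-\delta)n}$. For this vector the bound on $d(-n,n)$ and \eqref{norm} give
\begin{equation}\label{tang}
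\ell_{\pm n}\ge(1-3\delta)n,\qquad|\Theta_{-n,n}|\le M^{-(2-7\delta)n}.
\end{equation}
Fix $w_0$, and fix a line parallel to it with arclength parameter $t$. We estimate the measure of the set of $t$ at which the line is in $Z_n$ and \eqref{tang} holds.

\smallskip
\emph{Step 1: classes and clean times.}
We traverse the steps away from time $0$, using $F^{-1}$ on the negative side. A step is \emph{defective} if it is bad, or if it multiplies $|w|$ by less than $M/2$. A good step multiplies $|w|$ by at most $2M$. By \eqref{tang}, at most $9\delta n$ steps on each side decrease $|w|$. By (P4), a defective step is bad, or is the first on its side, or follows a step that is bad or decreases $|w|$. So there are at most $24\delta n$ defective steps.

Group the parameters $t$ according to the set of bad steps, the set of defective steps, and the integers $\lfloor10\ell_j\rfloor$, $|j|\le n$. There are at most $C^n$ classes. Fix one class $\Z$.

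A time $k$ is \emph{clean} if, for every $i\ge1$, at most $\theta i$ steps between $k-i$ and $k+i$ are defective. In particular, no step at distance less than $1/\theta-1$ from $k$ is defective. By the Hardy--Littlewood inequality the number of times that are not clean is at most an absolute constant times $\theta n$, hence less than $n/200$. If $k$ is clean and $j$ lies on the same side of $0$, with $0\le|j|\le n$, then
\begin{equation}\label{clean}
\big|\ell_j-\ell_k-(|j|-|k|)\big|\le7\theta|j-k|\le|j-k|/1000 .
\end{equation}

At one point of $\Z$, consider the intervals of length $0.9$ centered at the numbers $\ell_{-k}$, for $-k$ clean and $0.1n\le k\le0.9n$. By \eqref{clean} they are disjoint, lie in $[0.09n,0.91n]$, and have total length at least $0.71n$. The same holds for the intervals centered at $\ell_l+4$, for $l$ clean and $0.1n\le l\le0.9n$. The two families overlap in length at least $0.6n$. So at least $0.6n$ of these values of $k$ have a partner $l$ such that
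\begin{equation}\label{partner}
M^{-6}\le|w_l|/|w_{-k}|\le M^{-2}\qquad\text{throughout }\Z .
\end{equation}

Fix such $k,l$ and a point $t_0\in\Z$. Put $W=|w_{-k}(t_0)|$ and $s=W(t-t_0)$. We will prove:
\begin{equation}\label{porous}
\text{$\Z\cap\{|s|\le\beta/4\}$ is covered by three $s$-intervals of length $CM^{-1/3}$.}
\end{equation}

We first record the directions of $w_j$ for $t\in\Z$. A backward step that is not defective leaves $w$ at an angle $O(M^{-2})$ from the vertical. Each further one multiplies this angle by $O(M^{-2})$, up to an error $O(\kappa)$, because $A_a$ preserves the vertical. Hence $w_j$ is within an angle $M^{-N}$ of the vertical for $|j+k|\le20$. By (P2), $w_j$ is within an angle $O(M^{-2})$ of the horizontal for $l\le j\le l+20$.

\smallskip
\emph{Step 2: the inner sum is almost a quadratic polynomial.}
For $-k\le j\le l$ let $\gamma_j(s)$ be the image under $F^j$ of the point of the line with parameter $s$. Primes denote $d/ds$. Let $i=i(j)$ be the number of steps from $j$ to the end, $-k$ or $l$, of its side. By \eqref{clean} and \eqref{partner},
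\begin{equation}\label{speed}
M^{-6-1.001i}\le|\gamma_j'(0)|\le M^{-0.999i},\qquad|\gamma_j'(0)|\le M^{-2}\ \text{ for }j\ge0 .
\end{equation}

Consider the maximal interval around $0$ in $\{|s|\le\beta/4\}$ on which $\gamma_j(s)\in Q_{-2}$ and $|\gamma_j'(s)|\le2|\gamma_j'(0)|$ for all $j$, and $\gamma_j(s)\in G_1$ for all good steps $j\in[-k,l)$. A bad step from the index $i'$ to the index $i'-1$ has $i'\ge1/\theta$. So, on this interval, the derivatives of orders $2$ to $4$ of the step leaving the index $i'$ are at most $M^{-N+i'/1000}$. The first derivative of the passage from the index $i'-1$ to the index $i$ is at most $M^{i'-i+i'/1000}$.

Differentiate $\gamma_{j\pm1}=F^{\pm1}\circ\gamma_j$ a number $p\ge2$ of times. The result is a linear recursion for $\gamma_j^{(p)}$, with $\gamma_0^{(p)}=0$. Each source term is a higher derivative of $F^{\pm1}$ applied to at least two derivatives of $\gamma_j$ whose orders add up to $p$. By induction on $p$, for $p=2,3,4$,
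\begin{equation}\label{higher}
|\gamma_j^{(p)}|\le C\sum_{i'>i}M^{-N+(i'-i)-pi'+(3p-2)i'/1000}\le CM^{-N-pi+(3p-2)i/1000}.
\end{equation}
In particular
\begin{equation}\label{straight}
|\gamma_j'(s)-\gamma_j'(0)|\le CM^{6-N}|\gamma_j'(0)| .
\end{equation}
For $j\ge-k+2$ the curve $\gamma_j$ therefore moves by less than $M^{-3/2}$. For $j=-k,-k+1$ it moves by less than $\beta/3$ vertically and by less than $M^{-3/2}$ horizontally. By (P3), the maximal interval is all of $\{|s|\le\beta/4\}$.

We have $W^2b_j=b(\gamma_j,\gamma_j')$. On $|v|=1$ the derivatives of $b$ of order at most $3$ are bounded by $M^{C_1}$, with $C_1$ absolute. Those that involve the variable $z$ carry, in addition, a higher derivative of $F$ as a factor. So each term of $(W^2b_j)'''$ contains a higher derivative of $F$ or some $\gamma_j^{(p)}$ with $p\ge2$, and thus a factor $M^{-N}$. By \eqref{speed} and \eqref{higher}, homogeneity costs a factor $CM^{12+2.002i}$, while the three derivatives gain at least $M^{-2.96i}$. Therefore
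\[
|(W^2b_j)'''|\le M^{C_2-N-0.9i},
\]
with $C_2$ absolute. Summing over $j$, for $N$ large we get a polynomial $\Pi$ of degree at most $2$ such that
\begin{equation}\label{inner}
W^2\Theta_{-k,l}=\Pi(s)+O(M^{-4}),\qquad|s|\le\beta/4 .
\end{equation}

\smallskip
\emph{Step 3: the outer sums.}
Now let $t\in\Z$ and $|s|\le\beta/4$. By \eqref{frame}, \eqref{clean} and \eqref{partner}, a step that lies $i$ steps beyond $l$ or $-k$ has $W^2|b_j|\le M^{18-1.9i}$. So all the steps with $j\ge l+20$ or $j<-k-20$ contribute $O(M^{-4})$ in total. In the remaining $40$ steps we may replace $DF$ by the matrices $A_a$, at a cost $O(M^{-4})$, because $\kappa$ is small.

For $v=(v^{(1)},v^{(2)})$ put $\varphi(v)=v^{(2)}/(v^{(1)}|v|^2)$. The vector $w_j^*+\varphi(w_j)w_j$ is vertical. Since $A_a$ preserves the vertical, its coefficient in \eqref{frame} is $\varphi(A_aw_j)-\varphi(w_j)$. The sum over $l\le j<l+20$ telescopes. With \eqref{straight} we obtain
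\begin{equation}\label{future}
W^2\Theta_{l,n}=-\varphi(\gamma_l'(s))+O(M^{-4})=-\varphi(\gamma_l'(0))+O(M^{-4}).
\end{equation}

For a vertical vector $w_j$, the coefficient of $A_a$ in \eqref{frame} is $-c_a/|w_{j+1}|^2$. For $-k-20\le j<-k$ the vector $w_j$ is vertical up to an angle $M^{-N}$, and $c_a\le M^{-2}$. Hence
\begin{equation}\label{past}
W^2\Theta_{-n,-k}=-c_a+O(M^{-4}),
\end{equation}
where $a$ labels the component of $G_1$ that contains $z_{-k-1}$. By \eqref{affine} the height of $z_{-k}$ is $a/M+O(M^{-1})$. By \eqref{straight} it is also $y_0\pm s+O(M^{-4})$, where $y_0$ and the sign do not depend on $s$. Thus
\[
c_a=M^{-2}(y_0\pm s)^3+O(M^{-3}).
\]

Finally, $W\le M^{0.91n}$, so $W^2|\Theta_{-n,n}|\le M^{-4}$ by \eqref{tang}. Adding \eqref{inner}, \eqref{future} and \eqref{past}, we find that a fixed monic cubic polynomial in $s$ is $O(M^{-1})$ on $\Z\cap\{|s|\le\beta/4\}$. So $s$ is within $CM^{-1/3}$ of one of its three complex roots. This proves \eqref{porous}.

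\smallskip
\emph{Step 4: covering.}
For each of the selected values of $k$ put $W_k=M^{\lfloor10\ell_{-k}\rfloor/10}$ and $\rho_k=\beta M^{-0.1}/(4W_k)$. These numbers depend only on the class. If $k'$ is the next selected value, then $\rho_{k'}\le M^{-0.8}\rho_k$. By \eqref{porous}, the part of $\Z$ in any $t$-interval of length $\rho_k$ is covered by intervals of length $\rho_{k'}$ with total length at most $M^{-1/5}\rho_k$. Iterating gives $|\Z|\le M^{-n/10}$. Summing over the classes and integrating over the lines, $|Z_n|\le C^nM^{-n/10}\le M^{-n/20}$.
\end{proof}

\subsubsection{Stopping times and strips}
Put $u_j(z)=DF^j(z)e_1$. Let $r^+(z)$ be the least $r\ge1$ such that
\[
|u_r(z)|<M^{(1-\eta)r},\quad\text{or more than $\eta r$ of the steps $0,\dots,r-1$ are bad.}
\]
If there is no such $r$, put $r^+(z)=\infty$. Define $r^-$ in the same way, with $F^{-1}$, $e_2$ and the steps $-1,\dots,-r$. If the first $n_0$ steps are good, then $r^\pm>n_0$. Hence
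\begin{equation}\label{early}
|\{r^\pm\le n_0\}|\le C\beta .
\end{equation}

The next two lemmas use only (P1)--(P4). They therefore hold for $r^-$ as well, with horizontal strips in place of vertical ones.

\begin{lem}\label{lem:strip}
Let $n_0<r=r^+(z)<\infty$. There is a curve $\Gamma_z=\{(g_z(y),y):y\in Y\}$ through $z$, with $|g_z'|\le M^{-1}$, such that $F^j(\Gamma_z)$ has length at most $M^{-0.8j}$ for $1\le j\le r$. Put
\[
T_z(A)=\{(x,y):y\in Y,\ |x-g_z(y)|\le AM^{-3r/2}\}.
\]
Then $T_z(10)\subset\Delta$, and every $z'\in T_z(10)$ satisfies
\[
|u_j(z')-u_j(z)|\le\tfrac1{10}|u_j(z)|\quad(0\le j\le r),\qquad|z_j'-z_j|\le M^{-3/2}\quad(2\le j\le r).
\]
\end{lem}

\begin{proof}
For $1\le j\le r$ we have $|u_j(z)|\ge M^{(1-2\eta)j}$, and at most $2\eta j$ of the first $j$ steps of $z$ are bad. In particular the first $1000$ steps are good. Let $U$ be the open set of points $z'$ such that $z_j'\in\inte G_1$ for every good step $j<r$ of $z$, and $|u_j(z')-u_j(z)|<\frac1{10}|u_j(z)|$ for $j\le r$.

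On $U$ use the frame \eqref{frame} with $w_j=u_j$. We have
\[
M^{0.99j}\le|u_j|\le M^{1.01j},\qquad|b_j|\le M^{-1.9(j+1)},\qquad\|D^2F(z_j')\|\le M^{-1+0.01j}.
\]
For $j\ge1000$ the last two bounds follow from \eqref{frame} and (P1). For $j<1000$ they follow from (P2), because $u_j$ has slope $O(M^{-2})$ and so $|DF\,u_j^\perp|\le C|u_j|/M$.

By \eqref{norm}, $\|DF^{j-i}(z_i')\|\le3M^{-0.89i}|u_j|$ for $i\le j\le r$. For a vector $v$ at $z'$, with iterates $v_i$,
\[
\partial_vu_j=\sum_{i<j}DF^{j-i-1}(z'_{i+1})\,D^2F(z'_i)(u_i,v_i).
\]
Therefore
\begin{equation}\label{dist}
|\partial_vu_j|\le\frac3M\,|u_j|\sum_{i<j}M^{0.13i}|v_i| .
\end{equation}

Consider on $U$ the vector field $v=e_2-\Theta_{0,r}e_1$. Its iterates are $v_j=u_j^*-\Theta_{j,r}u_j$. Hence $|v_j|\le M^{-0.8j}$ for $1\le j\le r$, and the horizontal components of $v_0$ and $v_1$ are $O(M^{-1.9})$.

Start at $z$, follow this field to any height in $Y$, and then move horizontally by at most $10M^{-3r/2}$. As long as the path stays in $U$, \eqref{dist} shows that each $u_j$ changes by a relative amount $O(M^{-1})$. The $j$-th iterate of the path moves by at most $M^{-0.8j}+M^{-3}$ for $j\ge1$, and its horizontal displacement is less than $M^{-3/2}$ for $j=0,1$. By (P3) the path cannot leave $U$. The integral curve through $z$ is the required $\Gamma_z$.
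\end{proof}

\subsubsection{Loops and approximate independence}
A time interval $[i,j]$ is a \emph{loop} of the orbit of $z$ if $j-i\ge n_0$ and $d(i,j)\le\eta(j-i)$. Let $L_n$ be the set of $z\in\Delta$ such that either $z_i\notin G_3$ for some $|i|\le n_0+1$, or $0$ belongs to a loop of length at most $n$.

\begin{lem}\label{lem:loop}
Let $n_0<r=r^+(z)\le n$ and $z'\in T_z(1)$. Then at least $\eta r/12$ of the points $z'_0,\dots,z'_{r-1}$ lie in $L_n$.
\end{lem}

\begin{proof}
If a step $j<r$ of $z$ is bad, then $j\ge2$, and $z_j'\notin G_3$ by Lemma~\ref{lem:strip} and (P3). This settles the case of more than $\eta r$ bad steps.

In the other case, write $u_j=u_j(z')$. By Lemma~\ref{lem:strip}, $|u_r|\le2M^{(1-\eta)r}$ and $|u_j|\ge1$ for $0\le j\le r$. Call a step $j$ \emph{weak} if $|u_{j+1}|<\frac M2|u_j|$. No step contracts by more than $M^5$, so at least $\eta r/12$ steps are weak. We show that $z_j'\in L_n$ for each weak step $j$.

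We may assume that $z_i'\in G_3$ for $|i-j|\le n_0+1$. A step from $G_3$ is not weak if it starts with the vector $e_1$. So $j\ge1$, and by (P4) the step $j-1$ decreases $|u|$ and is weak too. Repeating this, we get $j\ge n_0$ and $|u_{j-n_0}|>\dots>|u_j|$.

Let $i$ be the last time before $j$ with $|u_i|\le|u_j|$. It exists because $|u_0|=1$, and $j-i>n_0$. We have $|u_l|\ge|u_j|$ for $i<l\le j$, and $|u_i|\ge M^{-5}|u_j|$. By \eqref{frame} and \eqref{norm},
\[
\|DF^{j-i}(z'_i)\|\le(j-i+2)M^5\le M^{\eta(j-i)} .
\]
So $[i,j]$ is a loop of length at most $n$.
\end{proof}

\begin{lem}\label{lem:product}
For every $n$,
\[
|\{r^+\le n\}|\le C\beta+C|L_n|,\qquad|\{r^+\le n\}\cap\{r^-\le n\}|\le C\beta+C|L_n|^2 .
\]
\end{lem}

\begin{proof}
Suppose that $n_0<r=r^+(z)\le r^+(z')\le n$ and that $T_z(1)$ meets $T_{z'}(1)$. We claim that $z'\in T_z(10)$.

Put $\rho=M^{-3r/2}$. At some height the curves $\Gamma_z$ and $\Gamma_{z'}$ are at most $2\rho$ apart. If the claim fails, at another height they are exactly $10\rho$ apart. The two horizontal segments that join them at these heights lie in $T_z(10)$. By Lemma~\ref{lem:strip}, the endpoints of their images under $F^r$ are at distance at most $2.2\rho|u_r(z)|$ and at least $9\rho|u_r(z)|$, respectively. But $F^r(\Gamma_z)$ and $F^r(\Gamma_{z'})$ have length at most $M^{-0.8r}$, whereas $\rho|u_r(z)|\ge M^{-0.51r}$. This is a contradiction.

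Choose a maximal disjoint family of strips $T_z(1)$, going through $r=n_0+1,\dots,n$ in increasing order. It is finite. By the claim, the corresponding strips $T_z(10)$ cover $\{n_0<r^+\le n\}$. By Lemma~\ref{lem:loop} and the maximal ergodic theorem for $F|_\Delta$, the chosen strips have total area at most $12|L_n|/\eta$. With \eqref{early} this gives the first inequality.

Do the same for $r^-$. An almost vertical strip of width $\rho$ and an almost horizontal strip of width $\rho'$ meet in area at most $2\rho\rho'$. Summing over all pairs of enlarged strips gives the second inequality.
\end{proof}

\subsubsection{Conclusion of the proof}
Put
\[
D_n=(\Delta\setminus G_2)\cup\big(\{r^+\le n\}\cap\{r^-\le n\}\big).
\]
Let $[0,m]$ be a loop of $z$ with $m\le n+1$, and let $k=\lfloor m/2\rfloor$. We claim that either $z_k\in Z_k$, or at least $\eta m$ of the points $z_0,\dots,z_m$ lie in $D_n$.

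Suppose that the second alternative fails. Then the loop has fewer than $\eta m\le\delta k$ bad steps, and there is $t$ with $|t-k|\le\eta m$ and $z_t\notin D_n$. Also $d(0,2k)\le\eta m+5\le6\eta k$. If $r^+(z_t)>n$, then $d(t,m)\ge(1-\eta)(m-t)$, so $d(k,2k)\ge(1-22\eta)k$. If $r^-(z_t)>n$, then $d(0,t)\ge(1-\eta)t$, so $d(0,k)\ge(1-19\eta)k$ and $d(k,2k)\ge(1-25\eta)k$. In both cases $z_k\in Z_k$, as claimed.

We now estimate $|L_{n+1}|$. If $0$ belongs to a loop of the second kind, then $D_n$ is visited with frequency at least $\eta/2$ on a time interval that starts or ends at $0$. The maximal ergodic theorem for $F$ and $F^{-1}$ gives
\[
|L_{n+1}|\le C\beta+\frac4\eta|D_n|+\sum_{k\ge n_0/3}(2k+3)|Z_k| .
\]
By Lemma~\ref{lem:cancel} the sum is less than $\beta$ for large $M$. By Lemma~\ref{lem:product} there is a constant $C_*$, independent of $\beta$, $M$ and $n$, such that
\[
|L_{n+1}|\le C_*\beta+C_*|L_n|^2,\qquad|L_1|\le C_*\beta .
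\]
Choose $\beta<1/(4C_*^2)$. By induction $|L_n|\le2C_*\beta$ for all $n$. Lemma~\ref{lem:product} now gives $|\{r^+<\infty\}|\le C\beta$, which is less than $1/2$ for small $\beta$. On $\{r^+=\infty\}$ we have $\chi\ge(1-\eta)\log M\ge1$. So $\{z\in\Delta:\chi(z)\ge1\}$ is the required invariant set. \qed

\subsection{Proof of Proposition \ref{prop:H3}}

Openness follows from the compactness of the circle of parameters $c$. We construct a potential that satisfies \textbf{H3}.

Write $\mathsf T(x,y)=(x+y,y)$ and $\mathsf S_\psi(x,y)=(x,y+\psi(x))$. In the coordinates $(x-y,x)$ the maps $\mathsf{TS}_\psi$ are the H\'enon-like maps of (A4). So there are smooth functions $\psi_0,\dots,\psi_{m-1}$, which we may take with compact support, and $\tau>0$, such that
\begin{equation}\label{henon}
\mathsf{TS}_{s\psi_{m-1}}\circ\dots\circ\mathsf{TS}_{s\psi_0}\big|_{\D}\in\U\qquad\text{for }|s-1|\le\tau .
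\end{equation}

Choose finitely many real numbers $k_i$ such that, for each $E\in[1,e^\lambda]$ and each sign, $|\pm k_i/E-1|\le\tau$ for some $i$. Choose $t_i$ so that the points $t_{ij}=t_i+j/m$, $0\le j<m$, are all distinct in $\T$. For small $\rho$ define
\[
\M'(t_{ij}+\rho x)=-\lambda k_i\rho\,\psi_j(x)
\]
on fixed disjoint neighborhoods of these points. Extend $\M'$ smoothly to $\T$ with zero mean.

Given $c$ and a sign, take $E_c\in[1,e^\lambda]$ with $c-\lambda^{-1}\log E_c\equiv1/m\pmod 1$, and take the corresponding index $i$. Near $(t_{ij},E_c)$ use the coordinates
\[
t=t_{ij}+\rho x,\qquad E=E_c(1-\lambda\rho y).
\]
The map \eqref{sep} sends the $j$-th chart to the next one, cyclically. In these coordinates it is $\mathsf{TS}_{s\psi_j}+O(\rho)$ in $C^4$ on compact sets, with $s=\pm k_i/E_c$, uniformly in $c$. By \eqref{henon}, \textbf{H3} holds for small $\rho$.

Every smooth $\M$ is a Melnikov potential. To see this, let $\sigma$ be the time coordinate in a flow box on the separatrix, and take $h=\zeta\cdot\M(t-\sigma)$, where $\zeta$ is a bump function whose integral along the separatrix is $1$. For the pendulum, $q$ is monotone along the separatrix, so $\sigma$ and $\zeta$ can be taken as functions of $q$ alone. The map $h\mapsto\M$ is continuous from $C^6$ to $C^5$. Hence we may approximate $h$ by a trigonometric polynomial. \qed

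\subsection{Proof of Theorem \ref{thm:layer}}\label{sec:layer}

The proof uses only that $P$ is a smooth Hamiltonian on a surface, with a saddle and a homoclinic orbit to it. We will need this generality in Section~\ref{sec:generic}.

Take the coordinates $(u,v)$ of (A3). Reversing the signs of the area form and of the Hamiltonian if necessary, we may assume that the separatrix leaves along $u>0$ and returns along $v>0$. The perturbed periodic orbit and its local invariant manifolds depend smoothly on $(t,\eps)$. Two time-periodic shears, each $O(\eps)$-close to the identity, move these manifolds to the axes. After we discard a function of $t$, the Hamiltonian becomes
\[
H=\mathcal N(uv)+\eps\,uv\,R(u,v,t,\eps),
\]
with $R$ smooth.

Fix a small $\rho_0$. On the sections $\{u=\rho_0\}$ and $\{v=\rho_0\}$ of the extended phase space, use the coordinates $t$ and $E=H/|\eps|$. The transitions between the sections preserve $dt\wedge dE$. All estimates below are in $C^4$, for $E$ in compact subsets of $(0,\infty)$.

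The transition from $\{u=\rho_0\}$ to $\{v=\rho_0\}$ along the separatrix takes bounded time. It is smooth in $(t,H,\eps)$, and for $\eps=0$ it preserves $H$. The curves $H=0$ on the two sections are the traces of the unstable and the stable manifold. By Melnikov's formula (A3), after a shift of the origin of $t$, the transition is
\[
(t,E)\mapsto(t+\mathrm{const},\ E\pm\M'(t))+O(\eps).
\]

Near the saddle use the variables $(\log u,\log v,t)$. On the region $uv=O(\eps)$ the vector field is $(\lambda,-\lambda,1)+O(\eps)$, and the same bound holds for the derivatives of the error. The passage takes a time $O(\log(1/|\eps|))$. By Gronwall's inequality, the transition from $\{v=\rho_0\}$ to $\{u=\rho_0\}$ is
\[
(t,E)\mapsto\big(t+\mathrm{const}-\lambda^{-1}\log(|\eps|E),\ E\big)+O(\eps\log|\eps|).
\]

Thus the return map $\mathcal R_\eps$ to $\{u=\rho_0\}$ is $\mathcal S^\pm_{c(\eps)}+o(1)$, where $c(\eps)=\mathrm{const}-\lambda^{-1}\log|\eps|$. By \textbf{H3} and compactness, for every small $\eps\neq0$ the map $\mathcal R_\eps$ has a baker island, with $(m,\Psi)$ taken from a fixed finite list.

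Lift $\Psi(\D)$ to real values of $t$, and transport it by the flow to the slice $t=0$. This takes bounded time, while returns to the section take a time of order $\log(1/|\eps|)$. So the transport is an embedding, and it has constant Jacobian. It conjugates $\mathcal R_\eps^m$ to an iterate of $f_\eps$. Hence $f_\eps$ has a baker island.

By Theorem~\ref{thm:open}, $\mathcal R_\eps$ has an invariant set on which its exponent is at least $1/m$, and the flux through this set is at least a constant times $|\eps|$. Let $K_\eps$ be the slice at $t=0$ of the union of the orbits through this set. These orbits stay in $\{|P|\le C_0|\eps|\}$. The area of $K_\eps$ equals the volume of that union, which is the integral of the return time against the flux. The exponent of the flow is that of the return map divided by the mean return time. Both estimates follow. \qed

\subsection{Proof of Theorems \ref{thm:families} and \ref{thm:generic}}\label{sec:generic}

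\subsubsection{A preliminary lemma}

\begin{lem}\label{lem:insert}
Let $f_a$, with $a$ in a compact interval, be a smooth family of area preserving maps that has invariant circles and normal forms as in \textup{(A2)}. Then there are Hamiltonian diffeomorphisms $g_a$ such that $f_a\circ g_a$ has a baker island for every $a$. The support of $g_a$ and the orbit of the island can be taken arbitrarily close to the circle. The Hamiltonians generating $g_a$ can be taken arbitrarily $C^\infty$-small in all variables, including $a$.
\end{lem}

\begin{proof}
We make three perturbations. Each is chosen as small as we please once the previous ones are fixed.

Take the normal form $f_a=T_a+O(I^K)$, where $T_a(\phi,I)=(\phi+\omega_a(I),I)$. The map $f_a^{-1}T_a$ fixes the circle, so it is exact, and it is tangent to the identity to high order along the circle. Cut off its generating function at $|I|\sim\rho$. This gives $g^1_a$ with $f_ag^1_a=T_a$ near the circle. For any given $k$, it tends to the identity in $C^k$ as $\rho\to0$, jointly with $a$, provided $K$ is large.

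Choose a reduced fraction $j/m$ so close to $\alpha$ that the solution $I_a$ of $\omega_a(I_a)=j/m$ lies in this integrable region for all $a$. By the twist condition,
\[
\int_{I_a}^I(m\omega_a-j)=\pm\tfrac12y_a(I)^2
\]
for a smooth local coordinate $y=y_a(I)$. Put $x=\pm\phi/y_a'(I)$. Near $(0,I_a)$ the chart $(x,y)$ has Jacobian $\pm1$, and in it $T_a^m=\mathsf T$ for every $a$. Fix a small disc around the origin of this chart that is disjoint from its first $m-1$ iterates. The remaining perturbations are supported in this disc, and in the chart they do not depend on $a$.

Let $g^2$ be a cut-off of the shear $(x,y)\mapsto(x,y-\nu x)$, where $\nu=2-2\cos(2\pi/m')$ and $m'$ is large. Near the origin $\mathsf Tg^2$ is linear and has order $m'$. So there is a disc $U'$ that is disjoint from its first $m'-1$ iterates and on which $(\mathsf Tg^2)^{m'}$ is the identity. If $g^3$ is supported in $U'$, then $(\mathsf Tg^2g^3)^{m'}=g^3$ on $U'$.

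Finally, take a small autonomous Hamiltonian, supported in $U'$, that has a saddle with a homoclinic orbit. By the proof of Proposition~\ref{prop:H3}, it admits a perturbation supported in $U'$ that satisfies \textbf{H3}. Let $g^3$ be the time-one map for a small value of the perturbation parameter. By Section~\ref{sec:layer}, $g^3$ has a baker island. Then $g_a=g_a^1g^2g^3$ is as required.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:families}}
The annulus $\mathcal A$ contains a periodic orbit of $P$ with non-zero twist and Diophantine frequency. Let $\mathcal V_R$ be the open set of $h$ whose $C^k$ norm on a compact neighborhood of this orbit is less than $R$, with $k$ large and fixed. By (A2) there is $\eps_R>0$ such that Lemma~\ref{lem:insert} applies to the family $f_\eps$, $|\eps|\le2\eps_R$, for all $h\in\mathcal V_R$.

Let $\mathcal G_{R,j}$ be the set of $h\in\mathcal V_R$ such that $f_\eps$ has a baker island with orbit in $\mathcal A$ whenever $1/j\le|\eps|\le\eps_R$. It is open by compactness. We show that it is dense in $\mathcal V_R$.

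Let $G_\eps(\cdot,t)$ generate the map $g_\eps$ of Lemma~\ref{lem:insert}. After reparametrizing time, we may assume that $G_\eps$ vanishes near $t=0$ and $t=1$. If $\phi_\eps^t$ is the flow of \eqref{ham} starting at time $0$, then $f_\eps g_\eps$ is the time-one map of
\[
H_\eps+G_\eps\big((\phi_\eps^t)^{-1}(\cdot),t\big),\qquad0\le t\le1,
\]
which extends periodically in $t$. Multiply the added term by a function of $\eps$ that equals $1$ for $1/j\le|\eps|\le\eps_R$ and vanishes near $0$ and near $\pm2\eps_R$. Dividing by $\eps$, we obtain an arbitrarily small correction that moves $h$ into $\mathcal G_{R,j}$.

The required residual set is the intersection, over all positive integers $R$ and $j$, of the open and dense sets $\mathcal G_{R,j}\cup(\overline{\mathcal V_R})^c$. For $h$ in it, take $\eps_0(h)=\eps_R$, with any $R$ such that $h\in\mathcal V_R$. \qed

\subsubsection{Proof of Theorem \ref{thm:generic}}
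Having a baker island is an open property in each of these topologies. It remains to prove that it is dense.

Let $f$ be of class $C^r$, with an elliptic point of period $k$. Area preserving $C^\infty$ diffeomorphisms are $C^r$-dense \cite{Zeh77} and elliptic points persist, so we may assume that $f$ is $C^\infty$. A small local perturbation makes the point non-resonant, with non-zero first Birkhoff invariant. By (A2), $f^k$ then has Diophantine invariant circles with twist arbitrarily close to the point. Take one that is disjoint from its first $k-1$ images under $f$, and apply Lemma~\ref{lem:insert} to $f^k$, with no parameter. Near the circle $(fg)^k=f^kg$, so $fg$ has a baker island.

In the analytic case, $\U$ contains polynomial maps by (A4). So every universal map has a baker island, and universal maps are dense by (A5). \qed

\appendix

\section{A brief summary of the results used}\label{app}

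\textbf{(A1)} \emph{Invariant curves} \cite[Ch.~IV]{Her83}. Consider a smooth integrable twist map of an annulus. Every map that is sufficiently $C^4$-close to it, and under which each essential closed curve meets its image, has an invariant curve close to one of the unperturbed circles. The intersection property holds when the map extends to an area preserving embedding of a disc containing the annulus.

\smallskip
\textbf{(A2)} \emph{KAM circles with parameters} \cite{Bos86,Her83}. Fix a smooth integrable twist map and a Diophantine number $\alpha$ in the interior of its range of rotation numbers. Let $f_a$ be a smooth family of exact area preserving maps, each sufficiently $C^k$-close to that map, for a suitable fixed $k$. Then $f_a$ has an invariant circle on which it is conjugate to the rotation by $\alpha$, and the circle and the conjugacy are smooth jointly with $a$. By Birkhoff's normalization, for each $K$ there are symplectic coordinates near the circle, smooth in $a$, in which
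\[
f_a(\phi,I)=(\phi+\omega_a(I),I)+O(I^K),\qquad\omega_a(0)=\alpha,\quad\omega_a'(0)\ne0 .
\]
Circles of this kind accumulate on every non-resonant elliptic fixed point with non-zero first Birkhoff invariant.

\smallskip
\textbf{(A3)} \emph{Saddles.} Near a saddle with exponent $\lambda$, a smooth Hamiltonian $P$ on a surface has smooth symplectic coordinates in which $P=\mathrm{const}+\mathcal N(uv)$, with $\mathcal N(0)=0$, $\mathcal N'(0)=\lambda$, $\dot u=\partial_vP$ and $\dot v=-\partial_uP$ \cite{CV79}. On a section transverse to a homoclinic orbit, the values of $P$ on the perturbed unstable and stable manifolds at time $t$ differ by $\pm\eps\M'(t+\mathrm{const})+O(\eps^2)$ \cite{Mel63,GL17}.

\smallskip
\textbf{(A4)} \emph{H\'enon-like approximation} \cite{Tur03}. Every smooth diffeomorphism of $\R^2$ that preserves area and orientation is a limit, in $C^r$ on compact sets for any finite $r$, of compositions of maps $(u,v)\mapsto(v,-u+\phi(v))$ with $\phi$ polynomial.

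\smallskip
\textbf{(A5)} \emph{Analytic universality} \cite{GT10}. Consider real-analytic area preserving maps of a planar domain, with the topology of uniform convergence on a fixed complex neighborhood. Among those with an elliptic periodic point, a generic map $f$ is universal. This means that the maps $\Psi^{-1}f^m\Psi$, with $m\ge1$ and $\Psi$ of constant Jacobian, approximate every real-analytic area preserving embedding of the closed disc into the plane. This result is used only for the analytic part of Theorem~\ref{thm:generic}.

\end{document}
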